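\documentclass[12pt,twoside]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\renewcommand{\bar}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hh}{\hat{h}}
\newcommand{\bB}{\bar{B}}
\newcommand{\bE}{\bar{E}}
\newcommand{\bH}{\bar{H}}
\newcommand{\bI}{\bar{I}}
\newcommand{\bM}{\bar{M}}
\newcommand{\bR}{\bar{R}}
\newcommand{\bS}{\bar{S}}
\newcommand{\bT}{\bar{T}}
\newcommand{\bD}{\bar{\Delta}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\divi}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{thmblank}{Theorem}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
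\newtheorem*{remarks}{Remarks}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\title[Galois orbits of Weierstrass points]{A Mumford--Neeman Theorem
for Galois orbits of Weierstrass points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\newcounter{bean}

\begin{abstract}
Let $C$ be a curve of genus at least two over a number field. We prove
that the Weierstrass points of all powers of an ample line bundle on $C$
form a set of bounded height, that their N\'eron--Tate heights converge
to an explicit limit, and that their Galois orbits equidistribute to the
Arakelov--Zhang measure at every place. The proof also answers, for
constant abelian varieties, a question of Amoroso, Masser, and Zannier.
Three examples show the need for our hypotheses.
\end{abstract}

\maketitle

A curve $C$ of genus $g\geq 2$ has no group law, but Mumford \cite{Mum}
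observed that it carries a substitute for the torsion points of an
elliptic curve. Let $L$ be a line bundle of degree $d\geq 2g-1$ on $C$,
and let $N=d-g+1$ be the dimension of its space of sections. A
{\em Weierstrass point} of $L$ is a point at which some nonzero section
vanishes to order at least $N$. In characteristic zero there are $gN^2$
such points, if each is counted with its {\em weight}, which is the
order of vanishing of the Wronskian. On an elliptic curve with origin
$O$, the Weierstrass points of $\calO(NO)$ are exactly the $N$-torsion
points. The analogy is supported by a well known result
\cite{Mum,Nee}:
\begin{thmblank}
{\rm (Mumford--Neeman)}
Let $L$ be an ample line bundle on a compact Riemann surface of positive
genus. As $n\to\infty$, the Weierstrass points of $L^{\otimes n}$,
counted with their weights, equidistribute to the Arakelov measure.
\end{thmblank}
Amini \cite{Ami} proved the corresponding statement, with Zhang's
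measure \cite{Zh1} as the limit, over non-archimedean fields of residue
characteristic zero.

Over a number field, much more is true of torsion points. They have
bounded height, and the Galois orbits of any sequence of distinct
torsion points equidistribute at every place \cite{SUZ,CL}. Our purpose
is to prove both statements for Weierstrass points. We use the following
notation.
\begin{tabbing}
\hspace{0.3in} \= \hspace{0.6in} \= \kill
\> $K$ \> a number field \\
\> $C$ \> a smooth projective geometrically connected curve over $K$ \\
\> $J$ \> the Jacobian of $C$, with a theta divisor $\Theta$ \\
\> $\hh$ \> the absolute N\'eron--Tate height for $\Theta+[-1]^*\Theta$ \\
\> $\omega$ \> the canonical bundle of $C$ \\
\> $\omega_a^2$ \> its admissible self-intersection \cite{Zh1}, divided
  by $[K:\QQ]$ \\
\> $\mu_v$ \> the Arakelov or Zhang measure on $C_v^{\an}$, for a place $v$ \\
\> $\xi(L)$ \> the class $L/\deg L-\omega/(2g-2)$ in $J(K)\otimes\QQ$
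\end{tabbing}

The arithmetic of Weierstrass points was studied by Silverman \cite{Sil}
for hyperelliptic curves, and then by Silverman and Voloch \cite{SV},
Burnol \cite{Bur}, and de Jong \cite{dJ1}. In particular, Burnol used
Arakelov theory to estimate the height of the Weierstrass divisor.
Estimates of that kind, like the theorems of Neeman and Amini, concern
an average over all $gN^2$ points. They say little about one Galois
orbit, which for all we know may be a tiny part of the divisor. The
equidistribution theorems for small points do not apply either, because
by Ullmo's theorem \cite{Ull} the curve $C$ has only finitely many
points of small height in $J$.

The problem can be restated in $J$, where a Weierstrass point is a point
of $C$ whose $N$-th multiple lies on a translate of $-\Theta$.
Habegger's bounded height theorem \cite{Hab} gives no information here,
since $C\times\Theta$ is a degenerate subvariety of $J^2$. For curves in
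tori, the analogous height bound is a theorem of Amoroso, Masser, and
Zannier \cite{AMZ}. In Section~2.3 of that paper they ask for an abelian
version, even in the case of a constant abelian variety. Recently,
Barroero, Dill, and K\"uhne \cite{BDK} strengthened a height inequality
of Vojta and R\'emond in order to treat the points of a curve having a
multiple on a second curve. They obtained the finiteness predicted by
the Zilber--Pink conjecture, and a proof of that conjecture for abelian
varieties over $\bar{\QQ}$ has been announced in \cite{OAI}. However,
the intersection of a curve with a divisor is not an unlikely one, and
the conjecture predicts nothing about its heights or its distribution.

Our result for Weierstrass points is the following. It is a special
case of Theorem~\ref{thm:main}, which concerns an arbitrary abelian
variety.
\begin{mthm}
{\rm (Arithmetic Mumford--Neeman Theorem)} \\
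Suppose that $C$ has genus $g\geq 2$. Let $L_1,L_2,\ldots$ be line
bundles on $C$, defined over $K$, of degrees $d_i\geq 2g-1$, and with
$\hh(\xi(L_i))$ bounded. Let $P_i\in C(\bar{K})$ be a Weierstrass point
of $L_i$, and suppose that the $P_i$ are pairwise distinct. Then
\begin{list}{\rm \alph{bean}.}{\usecounter{bean}}
\item the points $P_i$ have bounded height,
\item for every place $v$ of $K$, the uniform probability measure on the
Galois orbit of $P_i$ converges weakly to $\mu_v$, and
\item as $i\to\infty$,
$$\hh\left(P_i-\frac{L_i}{d_i}\right)
=\frac{\omega_a^2}{2g-2}+\frac{2g-2}{g}\,\hh(\xi(L_i))+o(1).$$
\end{list}
\end{mthm}
Since $\xi(L^{\otimes n})=\xi(L)$, the theorem applies to the powers of
any ample line bundle. For the classical higher order Weierstrass
points, which belong to the powers of $\omega$, the limit in (c) is
$\omega_a^2/(2g-2)$. We know of no earlier proof of (a) for $g\geq 3$,
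nor of (b) or (c) for any $g\geq 2$. Some finiteness statements that
follow are collected in Corollary~\ref{cor:finite}.

The proof combines two known methods. The variational principle of
Szpiro, Ullmo, and Zhang \cite{SUZ}, in the form given by Yuan
\cite{Yua1}, produces small sections of a line bundle on
$C\times\Theta$. That bundle changes with $i$, and so the sections may
well vanish at the points we care about. We handle the vanishing by the
method of Vojta \cite{Voj} and Faltings \cite{Fal}, as developed in
\cite{Bom,Rem}. The two methods can be combined because the product
theorem controls fields of definition as well as heights, and because
Cauchy's estimate, applied on small enough disks, loses only $o(N^2)$
where the usual argument loses $O(N^2)$.

Section~\ref{sect:adelic} recalls what we need about adelic line
bundles, and Section~\ref{sect:arcs} contains the product theorem and
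two local lemmas. In Section~\ref{sect:vojta} we introduce Vojta's line
bundles and compute with them; their small sections are the subject of
Section~\ref{sect:small}. The general theorem, the Main Theorem, and two
corollaries are proved in Section~\ref{sect:thm}. We close with examples
in Section~\ref{sect:ex}.

\section{Adelic line bundles}
\label{sect:adelic}

For a place $v$ of a number field $F$, let $|\cdot|_v$ extend a standard
absolute value of $\QQ$, let $\CC_v$ be the completed algebraic closure
of $F_v$, and put $n_v=[F_v:\QQ_v]/[F:\QQ]$. All heights and arithmetic
intersection numbers are formed with the weights $n_v$, so that they do
not change when $F$ is enlarged. Varieties are projective and
geometrically integral.

We use adelic line bundles in the sense of Zhang \cite{Zh2}; see also
\cite{YZ}. We write them additively, allow rational coefficients, and
omit pull-backs by projections from the notation. An adelic line bundle
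is {\em nef} if it is a limit of nef hermitian models, and
{\em integrable} if it is a difference of nef ones. It is
{\em effective} if some positive multiple has a nonzero section, defined
over the ground field, whose supremum norm is at most $1$ at every
place. Sums and pull-backs of nef bundles are nef, and sums of effective
bundles are effective.

Let $X$ be a variety of dimension $n$ over $F$. For integrable bundles
we have arithmetic intersection numbers $\bE_0\cdots\bE_n$, geometric
ones $E_1\cdots E_n$, and measures $c_1(\bE_1)_v\cdots c_1(\bE_n)_v$ on
$X_v^{\an}$ of total mass $E_1\cdots E_n$; see \cite{CL}. All of these
are multilinear, and they are nonnegative when the bundles are nef. The
number $\bE_0\cdots\bE_n$ is also nonnegative when $\bE_0$ is effective
and the other factors are nef. By \cite{CT}, if $\theta$ is a nonzero
section of $E_0$, then $\log\|\theta\|_v$ is integrable and
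\begin{equation}
\label{eq:induct}
\bE_0\cdots\bE_n=\bE_1\cdots\bE_n\cdot\divi\theta
-\sum_v n_v\int\log\|\theta\|_v\;c_1(\bE_1)_v\cdots c_1(\bE_n)_v .
\end{equation}

We will also use the {\em projection formula} for a surjection
$X\to Y$. An arithmetic intersection number with more than $\dim Y+1$
factors coming from $Y$ is zero. If $\dim Y+1$ factors come from $Y$, it
is the product of their intersection number on $Y$ with the geometric
intersection number of the other factors on the generic fiber.

For $\lambda\in\RR$, let $\bI(\lambda)$ be the trivial bundle with
$\|1\|_v=e^{-\lambda}$ at the archimedean places. Its height function is
the constant $\lambda$, and it is nef if $\lambda\geq 0$. Next, fix a
place $v$, and let $f$ be a function on $X_v^{\an}$ which is smooth if
$v$ is archimedean and a model function otherwise. Such functions are
dense among the continuous ones. Let $\bI(f)$ be the trivial bundle with
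$-n_v\log\|1\|_v=f$ and the trivial metric elsewhere. It is integrable,
its height at a point is the mean of $f$ over the Galois orbit, and
$$\bI(f)\cdot\bE_1\cdots\bE_n=\int f\;c_1(\bE_1)_v\cdots c_1(\bE_n)_v .$$

All our small sections come from Yuan's inequality; see \cite{Yua1},
Theorem~2.2, and \cite{YZ}, Section~5.2, for the adelic version.

\begin{thm}
\label{thm:yuan}
{\rm (Yuan)}
Let $\bE_1$ and $\bE_2$ be nef on $X$. If
$\bE_1^{n+1}>(n+1)\bE_1^{n}\cdot\bE_2$, then $\bE_1-\bE_2$ is effective.
\end{thm}

Finally, a rigidified line bundle $E$ on an abelian variety $A$ has a
canonical integrable metrization $\bE$, which is nef if $E$ is symmetric
and ample; see \cite{Zh2} and \cite{BG}, Chapter~9. The theorem of the
cube holds isometrically. Thus the map $\phi\mapsto\phi^*\bE$ on the
group $\Mor(X,A)$ is quadratic if $E$ is symmetric, linear if $E$ is
antisymmetric, and a polynomial of degree at most two in general. The
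archimedean curvature forms of $\bE$ are translation invariant. If
$j:C\to A$ is a morphism, $N\in\ZZ$, and $c\in A(K)$, then at every
place
\begin{equation}
\label{eq:curv}
c_1\big((Nj+c)^*\bE\big)_v=N^2\,c_1(j^*\bE)_v .
\end{equation}

\section{Arcs, frames, and the product theorem}
\label{sect:arcs}

For a subvariety $W$ of $\PP^a$ over $\bar{\QQ}$, let $h(W)\geq 0$ be
its Faltings height. It differs by $O(\deg W)$ from the height of the
Chow form, where the height $h(G)$ of a polynomial $G$ means the
projective height of its coefficients. The arithmetic B\'ezout theorem
\cite{BGS} states that if $G$ is a form not vanishing on $W$, then the
components of $W\cap\{G=0\}$ have total degree at most $\deg G\deg W$
and heights
$$O\big(\deg G\cdot h(W)+\deg W\cdot(h(G)+\deg G)\big),$$
with a constant depending only on $a$. We write $X_0,\ldots,X_a$ for the
coordinates of $\PP^a$, and $x_b=X_b/X_0$.

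\begin{lemma}
\label{lem:arc}
Let $W\subseteq\PP^a$ have dimension $w$ and degree at most $\delta$.
After a change of coordinates taken from a finite subset of
$\mathrm{GL}_{a+1}(\QQ)$ depending only on $a$ and $\delta$, the forms
$X_0,\ldots,X_w$ have no common zero on $W$. In any such coordinates the
following hold, with $c=c(a,\delta)$.
\begin{list}{\rm \alph{bean}.}{\usecounter{bean}}
\item For each $b>w$, there is a form $G_b(X_0,\ldots,X_w,X_b)$ of
degree $\deg W$, monic in $X_b$ and defined over the field of definition
of $W$, which vanishes on $W$ and has $h(G_b)\leq c(h(W)+1)$.
\item There are numbers $\kappa_v\geq 1$ with
$\sum n_v\log\kappa_v\leq c(h(W)+1)$ such that
$\max_{b\leq a}|X_b|_v\leq\kappa_v\max_{b\leq w}|X_b|_v$ on $W(\CC_v)$.
\item Let $Q\in W(\bar{\QQ})$ with $X_0(Q)\neq 0$, and let
$\zeta_1,\ldots,\zeta_w$ be roots of unity. Then there are an integer
$1\leq e\leq\delta$ and a formal arc $x(u)\in\bar{\QQ}[[u]]^a$ in $W$
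with $x(0)=Q$ and
$$x_b(u)=x_b(Q)+\zeta_b u^e\qquad(1\leq b\leq w).$$
Moreover, there are radii $0<\rho_v\leq 1$, almost all equal to $1$, with
$$\sum_v n_v\log\rho_v^{-1}\leq c\big(h(W)+h(Q)+1\big),$$
such that for all $b$ and all $n\geq 1$, the coefficient of $u^n$ in
$x_b(u)$ has $v$-adic absolute value at most $\rho_v^{-n}$.
\end{list}
\end{lemma}

{\bf Proof.}
The Chow form $\Phi$ of $W$ is a nonzero polynomial of bounded degree in
$w+1$ linear forms. Hence it is nonzero at the first $w+1$ rows of some
nonsingular integer matrix with bounded entries, which gives the
coordinates. Now regard $y_1,\ldots,y_w,y$ as variables, and consider
$$\Phi(X_1-y_1X_0,\ \ldots,\ X_w-y_wX_0,\ X_b-yX_0).$$
This polynomial vanishes at $(x_1,\ldots,x_w,x_b)$ for points of $W$. It
has total degree $\deg W$, and the coefficient of $y^{\deg W}$ is
$\pm\Phi(X_0,\ldots,X_w)\neq 0$. That proves (a), and (b) follows from
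the usual bound for the roots of a monic polynomial.

In (c), take the constant arc if $w=0$. Otherwise, the projection
$W\to\PP^w$ is finite. Consider the line through the image of $Q$ with
direction $(\zeta_b)$. Its preimage is cut out by $w-1$ linear forms,
and so it contains a curve through $Q$ which covers the line with degree
at most $\delta$. A branch of that curve at $Q$ provides the arc. By
(a), each series $x_b(u)$ satisfies a nontrivial polynomial equation in
two variables, of bounded degree and of height $O(h(W)+h(Q)+1)$. The
quantitative Eisenstein theorem (\cite{BB}, Theorem~1.2) states that the
$n$-th coefficient of such a series is bounded by $A'_vA_v^n$, where
$A_v,A'_v\geq 1$ and $\sum n_v\log(A'_vA_v)$ is bounded by a linear
function of the height of the equation. We take $\rho_v^{-1}$ to be the
product of the numbers $A'_vA_v$ over all $b$.
\qed

Now let $Y\subseteq\PP^{a'}\times\PP^a$ be a variety over $K$. For
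$z\in Y(\CC_v)$, let $B_v(z,r)$ be the set of $y\in Y(\CC_v)$ such that,
in each of the two factors, $y$ and $z$ have coordinate vectors with
$\|\mathbf{y}-\mathbf{z}\|<r\|\mathbf{z}\|$ for the maximum norm. A
{\em frame} for a line bundle on such a ball is a rational section with
no zero or pole there.

\begin{lemma}
\label{lem:frame}
Let $\bE$ be an adelic line bundle on $Y$ with integer coefficients, and
let $\eta>0$. Then there are numbers $0<r_v\leq 1$ and $\eta_v\geq 0$,
with $r_v=1$ and $\eta_v=0$ for almost all $v$ and
$\sum n_v\eta_v\leq\eta$, such that on every ball $B_v(z,r_v)$ there is
a frame $\mathbf{e}$ for which $\log\|\mathbf{e}\|_v$ varies by at most
$\eta_v$.
\end{lemma}

{\bf Proof.}
At almost every place, the metric comes from a line bundle on the
closure of $Y$ in the integral model of $\PP^{a'}\times\PP^a$. All
points of $B_v(z,1)$ have the same reduction, and a local generator of
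that line bundle is a frame of norm $1$.

At each of the other places, fix a small $\eta_v>0$, and cover the
compact space $Y_v^{\an}$ by open sets carrying frames as required.
Suppose that for every $n$, some ball $B_v(z_n,1/n)$ lies in none of
these sets. Let $z$ be a cluster point of the $z_n$, let $U$ be a member
of the cover containing $z$, and choose $y_n\in B_v(z_n,1/n)$ outside
$U$. The topology of $Y_v^{\an}$ is defined by the normalized absolute
values of bihomogeneous forms, and for each such function the difference
of its values at $y_n$ and $z_n$ tends to zero. Thus $z$ is a cluster
point of the $y_n$ as well, a contradiction.
\qed

Let $G$ be a nonzero form of bidegree $(e_1,e_2)$ on $\PP^1\times\PP^w$.
Expand it in affine coordinates centered at a point $z$ as
$\sum g_{\alpha\beta}\tau^{\alpha}y^{\beta}$, with $\beta$ a
multi-index. The {\em index} of $G$ at $z$ is the least value of
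$\alpha/e_1+|\beta|/e_2$ for which $g_{\alpha\beta}\neq 0$. We need
Faltings' product theorem \cite{Fal} in the following form, which is
contained in the Corollary in Section~1 of \cite{Eve}.

\begin{thm}
\label{thm:product}
{\rm (Faltings, Evertse)}
Given $w\geq 0$ and $0<\eps\leq 1$, there is a constant $c$ as follows.
Let $G$ be as above, with coefficients in a number field $F$ and with
$e_1/e_2\geq c$. Then any point at which $G$ has index greater than
$\eps$ lies on a proper subvariety $Z_1\times Z_2$ of $\PP^1\times\PP^w$,
where $Z_1$ and $Z_2$ have degree at most $c$, are defined over an
extension of $F$ of degree at most $c$, and satisfy
$$e_1h(Z_1)+e_2h(Z_2)\leq c\big(e_1+e_2+h(G)\big).$$
\end{thm}

The case $w=0$ is not in \cite{Eve}, but it is elementary. A root of
multiplicity greater than $\eps e_1$ has fewer than $1/\eps$ conjugates
over $F$, and the heights of all the roots add up to $h(G)+O(e_1)$.

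\section{Vojta bundles}
\label{sect:vojta}

From now on, $A$ is an abelian variety of dimension $g\geq 1$ over $K$,
embedded in $\PP^a$ by a symmetric very ample line bundle $H$. The genus
of $C$ plays no role until we return to Jacobians. We fix a morphism
$j:C\to A$ which {\em generates} $A$, meaning that $j(C)$ lies in no
translate of a proper abelian subvariety. We also fix positive integers
$N_i\to\infty$.

For a subvariety $W\subseteq A_{\bar{K}}$ of dimension $w$, let $K(W)$
be its field of definition, and put $h_{\bH}(W)=\bH^{w+1}\cdot W$. This
differs from $h(W)$ by $O(\deg W)$.

\begin{defin}
\label{def:mod}
A sequence of subvarieties $W_i\subsetneq A_{\bar{K}}$, all of the same
dimension, is {\em moderate} if the three quantities
$$\deg W_i,\qquad [K(W_i):K],\qquad h_{\bH}(W_i)/N_i^2$$
are bounded.
\end{defin}

For example, let $V\neq A$ be a fixed subvariety, and let $c_i\in A(K)$
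have height $O(N_i^2)$. Then $V-c_i$ is moderate. Indeed,
$(x-c_i)^*\bH+(x+c_i)^*\bH=2\bH+2c_i^*\bH$, and all the terms are nef,
so that $h_{\bH}(V-c_i)=O(1+h_{\bH}(c_i))$.

Given $W\neq A$ and $N\geq 1$, regard $X=C\times W$ as a variety over
$K(W)$, and define
\begin{equation}
\label{eq:Mdef}
\phi(t,x)=Nj(t)-x,\qquad \bM=\phi^*\bH .
\end{equation}
We call $\bM$ the {\em Vojta bundle} of $(W,N)$. It is nef, and by the
theorem of the cube,
\begin{gather}
\label{eq:parallel}
\bM+(Nj+x)^*\bH=2N^2j^*\bH+2\bH, \\
\label{eq:expand}
\bM=N^2j^*\bH-N\bar{\Pi}+\bH,
\end{gather}
where $\bar{\Pi}=(j+x)^*\bH-j^*\bH-\bH$ is a fixed bundle on
$C\times A$. On a power $X^m$, let $\phi_l$ denote $\phi$ applied to the
$l$-th factor, and put
$$\bS=\sum_{l=1}^{m}\phi_l^*\bH,\qquad
\bD=\sum_{l=1}^{m-1}(\phi_l-\phi_{l+1})^*\bH .$$
The parallelogram law shows that $4\bS-\bD$ is nef.

\begin{lemma}
\label{lem:geom}
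Let $w=\dim W$, fix an embedding $K\subseteq\CC$, and fix a K\"ahler
metric on $C(\CC)$.
\begin{list}{\rm \alph{bean}.}{\usecounter{bean}}
\item We have $M^{w+1}\geq N^2$.
\item Suppose that $w\leq g-2$ and that $W$ has finite stabilizer. Let
$m=g$ and $n=m(w+1)$. Then $\Delta^n\geq N^{2m}$. Moreover, for any
extension of the embedding to $K(W)$, the push-forward of $c_1(\bD)^n$
to $C(\CC)^m$ has density at most $N^{2m}(\deg W)^m\chi$, where $\chi$
is a continuous function which is independent of $W$ and $N$ and which
vanishes on the diagonal $t_1=\cdots=t_m$.
\end{list}
\end{lemma}

{\bf Proof.}
Identify all tangent spaces of $A$ by translation. The differential of
$\phi$ is then $N\,dj-dx$. Because $c_1(\bH)$ is translation invariant,
the top degree forms $c_1(\bM)^{w+1}$ and $c_1(\bD)^n$ are $N^2$ and
$N^{2m}$ times the corresponding forms for $N=1$. To prove the two lower
bounds, then, we may take $N=1$ and show that the maps defining $M$ and
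$\Delta$ are generically finite.

Let $Y=j(C)-W$. If $Y$ had dimension $w$, it would equal $j(t)-W$ for
every $t$. Then $W$ would be stable under all differences $j(t)-j(t')$,
and hence under $A$. Thus $\dim Y=w+1$, proving (a).

For (b), let $A_0$ be the identity component of the stabilizer of $Y$.
If $A_0\neq 0$, then $W+A_0$ has dimension at least $w+1$, and so
$j(t)-(W+A_0)=Y$ for every $t$. As before, this forces $W+A_0=A$, which
is impossible because $w+1<g$. Thus $A_0=0$, and no nonzero invariant
vector field is tangent to $Y$. It follows that the tangent spaces of
$Y$ at $g$ general points have intersection zero. The difference map
$Y^m\to A^{m-1}$ is therefore generically an immersion, as required.

Finally, give $W$ the metric induced by $c_1(\bH)$, and choose
orthonormal bases for the tangent spaces of the factors of
$C^m\times W^m$. Up to a constant, the density of $c_1(\bD)^n$ is the
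squared norm of the wedge product of the images of these vectors in the
tangent space of $A^{m-1}$. The vectors from $W^m$ have images of norm
at most $2$. The wedge product of the images of the $m$ vectors from
$C^m$ has squared norm $N^{2m}\chi_0(t_1,\ldots,t_m)$, with $\chi_0$
continuous. On the diagonal those images are linearly dependent, and so
$\chi_0=0$ there. Hadamard's inequality and integration over $W^m$
complete the proof.
\qed

The next lemma is the variational principle of \cite{SUZ,Yua1}, made
uniform along a moderate sequence. We write $X_i$, $\bM_i$, $\bS_i$, and
$\bD_i$ for the objects attached to $(W_i,N_i)$.

\begin{lemma}
\label{lem:perturb}
Let $W_i$ be moderate, let $m\geq 1$, and let $n=\dim X_i^m$. Let
$\bE_i$ be a nef bundle on $X_i^m$ such that $4\bS_i-\bE_i$ is nef and
$E_i^n\geq N_i^{2m}$. Fix an integrable bundle $\bB$ on $C^m$, and put
$\ell_i=\bE_i^{n}\cdot\bB/E_i^n$.
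\begin{list}{\rm \alph{bean}.}{\usecounter{bean}}
\item We have $E_i^n=O(N_i^{2m})$ and $\ell_i=O(1)$.
\item If $\inf_i\ell_i>0$, then for every small enough rational $t>0$,
the bundle $\bE_i+tN_i^2\bB$ is effective for all $i$.
\end{list}
\end{lemma}

{\bf Proof.}
Drop the index $i$, write $\bB=\bB_1-\bB_2$ with $\bB_1,\bB_2$ nef, and
set
$$\bR=N^2\Big(\bB_1+\bB_2+8\sum_l j(t_l)^*\bH\Big)+8\sum_l x_l^*\bH .$$
By \eqref{eq:parallel}, the bundles $\bR-\bE$, $\bR-N^2\bB_1$, and
$\bR-N^2\bB_2$ are nef. Since $\bR$ is a sum of bundles from $C^m$ and
$W^m$, the projection formula gives
$$R^n=O(N^{2m}),\qquad
\bR^{n+1}=O\big(N^{2m+2}+N^{2m}h_{\bH}(W)\big)=O(N^{2m+2}).$$
Part (a) follows, because $E^n\leq R^n$ and
$N^2|\bE^n\cdot\bB|\leq\bR^{n+1}$. For $0<t\leq 1$, expanding and
dropping nonnegative terms gives
\begin{multline*}
(\bE+tN^2\bB_1)^{n+1}-(n+1)(\bE+tN^2\bB_1)^n\cdot tN^2\bB_2 \\
\geq (n+1)\,t\,\big(N^2\,\bE^n\cdot\bB-2^n\,t\,\bR^{n+1}\big).
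\end{multline*}
In case (b), we have $N^2\bE^n\cdot\bB\geq(\inf\ell_i)N^{2m+2}$. The
right side is therefore positive for all $t$ below a bound independent
of $i$, and Theorem~\ref{thm:yuan} applies.
\qed

When $W$ is a divisor, the intersection numbers of the Vojta bundle can
be computed exactly.

\begin{lemma}
\label{lem:formula}
Let $V\subset A$ be a subvariety of codimension one over $K$, and let
$\bE$ be $\calO(V)$ with a canonical metric. Let $\gamma:C\to A$ be a
morphism over $K$, and let $\bM=(\gamma-x)^*\bH$ on $C\times V$. Then
for every integrable $\bB$ on $C$,
$$\bM^g\cdot\bB=(H^g)\,\bB\cdot\gamma^*\bE+\beta(\bB)
\qquad\text{and}\qquad M^g=(H^g)\deg\gamma^*E,$$
where $\beta(\bB)$ does not depend on $\gamma$.
\end{lemma}

{\bf Proof.}
We may assume that $\bB$ is nef. Extend $\bM$ to $C\times A$ by the same
formula, and apply \eqref{eq:induct} to the section $\theta$ defining
$V$. The left side of the first identity becomes
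\begin{equation}
\label{eq:split}
\bM^g\cdot\bB\cdot x^*\bE
+\sum_v n_v\int\log\|\theta(x)\|_v\;c_1(\bM)_v^g\,c_1(\bB)_v ,
\end{equation}
computed on $C\times A$.

Replace $\gamma$ by $k\gamma$ for $k\in\ZZ$. The measure in
\eqref{eq:split} is then a polynomial function of $k$. It is positive,
and its total mass is $(H^g)\deg B$ for every $k$. The integral of any
continuous function is therefore a bounded polynomial in $k$, and hence
a constant. Comparing $k=1$ with $k=0$, we see that the measure does not
depend on $\gamma$. We let $\beta(\bB)$ be the sum of integrals in
\eqref{eq:split}.

The involution $(t,x)\mapsto(t,\gamma(t)-x)$ turns the first term of
\eqref{eq:split} into $p(1)$, where $p$ is the polynomial
$$p(k)=(x^*\bH)^g\cdot\bB\cdot(\gamma-kx)^*\bE .$$
For $k\neq 0$, pull back by $(t,x)\mapsto(t,kx)$. That map has degree
$k^{2g}$ and multiplies $x^*\bH$ by $k^2$, so that $p(k)=p(1)$. Hence
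$p(1)=p(0)=(H^g)\,\bB\cdot\gamma^*\bE$. The second identity is the case
$\bB=\bI(1)$, for which $\beta(\bB)=0$.
\qed

\section{Small sections of Vojta bundles}
\label{sect:small}

In this section we fix pairwise distinct points $P_i\in C(\bar{K})$, and
we set
$$Q_i=N_i\,j(P_i),\qquad h_i=h_{\bH}(j(P_i)).$$
Thus $Q_i$ has height $N_i^2h_i$. If $Q_i\in W_i$, then
$\phi(P_i,Q_i)=0$, and so the point $(P_i,Q_i)$ has height zero with
respect to $\bM_i$.

\begin{defin}
\label{def:min}
A moderate sequence with $Q_i\in W_i$ is {\em minimal} if there is no
subsequence along which one can find a moderate sequence $W'_i$ with
$Q_i\in W'_i\subsetneq W_i$.
\end{defin}

Subsequences of minimal sequences are minimal. By induction on the
dimension, any moderate sequence with $Q_i\in W_i$ contains a minimal
one, after we pass to a subsequence.

If a small section of $\bM_i+N_i^2\bB$ did not vanish at $(P_i,Q_i)$,
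the product formula would give $h_{\bB}(P_i)\geq 0$. The following lemma
is the central step of the paper. It says that almost the same is true
whether or not the section vanishes.

\begin{lemma}
\label{lem:key}
Let $W_i$ be minimal, and let $\bB$ be an adelic line bundle on $C$.
Suppose that $\bM_i+N_i^2\bB$ is effective on $C\times W_i$ for every
$i$. Then
$$\liminf_{i\to\infty}\frac{h_{\bB}(P_i)}{1+h_i}\geq 0 .$$
\end{lemma}

{\bf Proof.}
If not, we may pass to a subsequence and assume that
\begin{equation}
\label{eq:contra}
h_{\bB}(P_i)\leq-\delta(1+h_i)
\end{equation}
for some $\delta>0$ and all $i$. Let $w=\dim W_i$, and embed $C$ in
$\PP^{a'}$, with coordinates $T_0,\ldots,T_{a'}$. After passing to a
further subsequence, we may assume that the coordinates are as in
Lemma~\ref{lem:arc} for $C$ and for every $W_i$, and that
$T_0(P_i)X_0(Q_i)\neq 0$. We will usually drop the index $i$. Two small
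parameters $\eps,\eta>0$ will be chosen at the end. The constants
$c_1,c_2,\ldots$ do not depend on $i$, $\eps$, or $\eta$.

{\em Step 1: an auxiliary form.}
Fix positive integers $q$ and $r$ such that $q\bB$ has integer
coefficients and $q(r\calO_C(1)-2j^*H-B)$ has a nonzero section $s_1$.
By hypothesis, there is a nonzero section $s$ of $k(\bM+N^2\bB)$,
defined over $K(W)$, with all supremum norms at most $1$. Here $k=k_i$
may be very large, and we may assume that $q$ divides it. Let $s_2$ be a
nonzero pull-back to $C\times W$ of one of the coordinates $X_b$ under
the map $Nj+x$. By \eqref{eq:parallel},
$$\sigma=s\cdot s_1^{kN^2/q}\cdot s_2^{k}$$
is a nonzero section of $\calO(rkN^2,2k)$ on $C\times W$. Compare the
canonical metric on $H$ with the standard one, and then use
Lemma~\ref{lem:arc}.b and the bound $h(W)=O(N^2)$. We obtain
$$|\sigma|_v\leq\lambda_v\,\max\{|T_0|_v,|T_1|_v\}^{rkN^2}
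\max_{b\leq w}|X_b|_v^{2k},
\qquad \sum_v n_v\log\lambda_v\leq c_1kN^2 .$$

The projection $\pi:C\times W\to\PP^1\times\PP^w$ is finite and
surjective, of degree $d=\deg C\deg W$. Its target is normal, and so the
coefficients of the characteristic polynomial of $\sigma$ are
bihomogeneous forms. In particular, the norm of $\sigma$ is a nonzero
form $G$ over $K(W)$, of bidegree
$$(e_1,e_2)=(drkN^2,\ 2dk).$$
By the Cayley--Hamilton theorem, $\sigma$ divides $\pi^*G$, and hence so
does $s$. The value of $G$ at a general point is a product of $d$ values
of $\sigma$. Cauchy's estimate on the unit polydisk therefore bounds the
coefficients of $G$ by $\lambda_v^d$, which gives $h(G)\leq c_2kN^2$.

{\em Step 2: the index is small.}
We claim that for all large $i$, the index of $G$ at $\pi(P,Q)$ is at
most $\eps$. Otherwise, since $e_1/e_2\to\infty$,
Theorem~\ref{thm:product} applies for infinitely many $i$. It provides
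$Z_1$ and $Z_2$ of bounded degree, defined over fields of bounded
degree, with
$$h(Z_1)=O(1),\qquad h(Z_2)=O(N^2).$$
If $Z_1$ is a point infinitely often, then infinitely many $P_i$ have
bounded degree and bounded height, contrary to Northcott's theorem. Thus
$Z_2\neq\PP^w$ infinitely often. By Lemma~\ref{lem:arc}.a, $Z_2$ then
lies on a hypersurface of bounded degree and of height $O(N^2)$, defined
over a field of bounded degree. Its equation is a form in
$X_0,\ldots,X_w$ which vanishes at $Q$ but not on $W$. Let $W'$ be a
component through $Q$ of its zero locus on $W$. By B\'ezout's theorem,
$W'$ has bounded degree, boundedly many conjugates, and height $O(N^2)$.
That contradicts minimality and proves the claim.

{\em Step 3: a leading coefficient.}
Take $i$ as in the claim. Tuples of roots of unity are Zariski dense.
Hence there is such a tuple $\zeta$ for which the expansion of $G$ at
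$\pi(P,Q)$, restricted to $y=\zeta u$, contains a monomial
$\tau^{\alpha_0}u^{\beta_0}$ with $\alpha_0\leq\eps e_1$ and
$\beta_0\leq\eps e_2$. Lemma~\ref{lem:arc}.c gives an arc $t(\tau)$ in
$C$ through $P$ and an arc $x(u)$ in $W$ through $Q$ with direction
$\zeta$. Their radii $\rho_v$ and $\rho'_v$ satisfy
\begin{equation}
\label{eq:radii}
\sum_v n_v\log\frac{1}{\rho_v}\leq c_3(1+h_i),\qquad
\sum_v n_v\log\frac{1}{\rho'_v}\leq c_3N^2(1+h_i).
\end{equation}
Write $s$ in terms of a local generator $\mathbf{e}$ at $(P,Q)$, and
substitute the arcs to obtain a power series
$\sum s_{\alpha\beta}\tau^{\alpha}u^{\beta}$. This series divides the
one obtained from $\pi^*G$, and the ramification of the arcs is bounded.
It follows that $s_{\alpha\beta}\neq 0$ for some
\begin{equation}
\label{eq:orders}
\alpha\leq c_4\,\eps\,kN^2,\qquad \beta\leq c_4\,\eps\,k .
\end{equation}
Choose such a pair which is minimal for the componentwise order. Then
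$\mathbf{s}=s_{\alpha\beta}\,\mathbf{e}(P,Q)$ is a nonzero algebraic
vector in the fiber at $(P,Q)$, and it does not depend on the choice of
$\mathbf{e}$. By the product formula,
\begin{equation}
\label{eq:prodform}
\sum_v n_v\log\|\mathbf{s}\|_v=-kN^2\,h_{\bB}(P).
\end{equation}

{\em Step 4: Cauchy's estimate.}
Apply Lemma~\ref{lem:frame}, with parameter $\eta$, to the three fixed
bundles $q(j^*\bH+\bB)$, $\bar{\Pi}$, and $\bH$ on $C\times A$. Let
$r_v$ be the least of the three radii, and let $\eta_v$ be the sum of
the three variations. By \eqref{eq:expand}, the bundle $k(\bM+N^2\bB)$
has a frame $\mathbf{e}$ on $B_v((P,Q),r_v)$ for which
$\log\|\mathbf{e}\|_v$ varies by at most $kN^2\eta_v$.

Put $r'_v=r_v/2$ if $v$ is archimedean and $r'_v=r_v$ otherwise. The
arcs converge on the bidisk $|\tau|_v<r'_v\rho_v$, $|u|_v<r'_v\rho'_v$
and map it into that ball. Thus $s/\mathbf{e}$ pulls back to an analytic
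function on the bidisk, bounded by
$\exp(kN^2\eta_v)/\|\mathbf{e}(P,Q)\|_v$. Cauchy's estimate gives
$$\log\|\mathbf{s}\|_v\leq kN^2\eta_v
+\alpha\log\frac{1}{r'_v\rho_v}+\beta\log\frac{1}{r'_v\rho'_v}.$$
Sum over $v$, and use \eqref{eq:radii}, \eqref{eq:orders}, and
\eqref{eq:prodform}. With $c(\eta)=\sum n_v\log(1/r'_v)$, which does not
depend on $i$ or $\eps$, we find that
$$-h_{\bB}(P_i)\leq 3\eta+c_5\,\eps\,\big(1+h_i+c(\eta)\big)$$
for all large $i$. Now choose $\eta=\delta/6$, and then choose $\eps$
with $c_5\eps(1+c(\eta))<\delta/2$. The inequality contradicts
\eqref{eq:contra}.
\qed

\begin{lemma}
\label{lem:limit}
Let $W_i$ be minimal, of dimension $w$. For an integrable bundle $\bB$
on $C$, put $\ell_i(\bB)=\bM_i^{w+1}\cdot\bB/M_i^{w+1}$. Then
\begin{list}{\rm \alph{bean}.}{\usecounter{bean}}
\item the heights $h_i$ are bounded,
\item $h_{\bB}(P_i)-\ell_i(\bB)\to 0$ for every such $\bB$, and
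\item $\bM_i^{w+2}=o(N_i^4)$.
\end{list}
\end{lemma}

{\bf Proof.}
By Lemma~\ref{lem:geom}.a, we may use Lemma~\ref{lem:perturb} with $m=1$
and $\bE_i=\bM_i$. In particular, $\ell_i(\bB)$ is bounded. Suppose that
$\inf\ell_i(\bB)>\lambda$ along some subsequence. Then
$\bM_i+tN_i^2(\bB-\bI(\lambda))$ is effective along it for a fixed
$t>0$, and Lemma~\ref{lem:key} gives
\begin{equation}
\label{eq:lower}
\liminf\frac{h_{\bB}(P_i)-\lambda}{1+h_i}\geq 0
\end{equation}
along the same subsequence.

First take $\bB=-j^*\bH$ and $\lambda$ sufficiently negative. If the
$h_i$ were unbounded, the left side of \eqref{eq:lower} would be at most
$-1$. This proves (a). Now \eqref{eq:lower} shows that
$\liminf h_{\bB}(P_i)\geq\lim\ell_i(\bB)$ along any subsequence for
which the limit exists. Applying that to both $\bB$ and $-\bB$ proves
(b).

If (c) fails, then $\bM_i^{w+2}\geq\delta N_i^4$ along a subsequence,
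with $\delta>0$. Since $M_i^{w+1}=O(N_i^2)$, Theorem~\ref{thm:yuan}
shows that $\bM_i-N_i^2\bI(\lambda)$ is effective there for a fixed
$\lambda>0$. In view of (a), that contradicts Lemma~\ref{lem:key}.
\qed

\section{The Equidistribution Theorem}
\label{sect:thm}

We can now state the general form of our result.

\begin{thm}
\label{thm:main}
Let $j:C\to A$ generate $A$, and let $V\subsetneq A$ be a subvariety,
all defined over $K$. Let $N_i\to\infty$ be positive integers, let
$c_i\in A(K)$ have height $O(N_i^2)$, and put $\gamma_i=N_ij+c_i$.
Suppose that $P_i\in C(\bar{K})$ are pairwise distinct points with
$\gamma_i(P_i)\in V$. Then
\begin{list}{\rm \alph{bean}.}{\usecounter{bean}}
\item $V$ has codimension one.
\item Let $\bE$ be $\calO(V)$ with a canonical metric. The points $P_i$
have bounded height, and for every integrable adelic line bundle $\bB$
on $C$,
$$h_{\bB}(P_i)=\frac{\bB\cdot\gamma_i^*\bE}{\deg\gamma_i^*E}+o(1).$$
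\item At every place $v$ of $K$, the Galois orbits of the $P_i$
equidistribute to the measure $c_1(j^*\bE)_v/\deg j^*E$.
\end{list}
\end{thm}

\begin{remarks}
\hspace{1pt}

\begin{list}{\rm \arabic{bean}.}{\usecounter{bean}}
\item
No relation is assumed between $N_i$ and the degree of $P_i$. The degree
tends to infinity by (b), but it may do so arbitrarily slowly as far as
the proof is concerned.

\item
The limit measure depends on the class of $V$. A reducible divisor must
therefore be treated one component at a time.

\item
Part (a) is a statement of Zilber--Pink type; compare \cite{BDK,OAI}.
Our contribution lies in parts (b) and (c). To prove them we need (a)
for subvarieties which vary with $i$, and that is the content of the
next lemma. Its proof adapts the argument of Ullmo \cite{Ull} and Zhang
\cite{Zh3} for the Bogomolov conjecture.
\end{list}
\end{remarks}

\begin{lemma}
\label{lem:codim}
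Let $P_i$ and $Q_i$ be as in Section~\ref{sect:small}. Then every
moderate sequence with $Q_i\in W_i$ has codimension one.
\end{lemma}

{\bf Proof of Lemma~\ref{lem:codim}.}
Among all counterexamples, for all choices of $K$, $A$, and $j$, take
one with $w=\dim W_i$ as small as possible. It is minimal, and
$w\leq g-2$.

We first show that $W_i$ has finite stabilizer for all large $i$. The
stabilizer is an intersection of translates of $W_i$, and so it has
bounded degree. There are only finitely many abelian subvarieties of
bounded degree. If the assertion fails, then, a fixed abelian subvariety
$A_0$ of dimension $b>0$ stabilizes infinitely many $W_i$. Enlarge $K$
so that $A_0$ is defined over it, and let $\psi:A\to A/A_0$ be the
quotient. Choose a symmetric very ample $H'$ on $A/A_0$ and an integer
$c$ such that $cH-\psi^*H'$ is ample. By the projection formula,
$$h_{\bar{H'}}(\psi(W_i))\leq(\psi^*\bar{H'})^{w-b+1}\cdot\bH^{b}\cdot W_i
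\leq c^{w-b+1}\,h_{\bH}(W_i),$$
and the degree of $\psi(W_i)$ is bounded in the same way. The images
$\psi(W_i)$ thus form a moderate sequence of the same codimension. They
give a counterexample for $\psi\circ j$ of smaller dimension, which is
impossible.

Discard finitely many terms, enlarge $K$ so that it has a complex place
$v$, and let $m=g$ and $n=m(w+1)$. By Lemma~\ref{lem:geom}, both $\bS_i$
and $\bD_i$ satisfy the hypotheses of Lemma~\ref{lem:perturb}. By the
projection formula, $\bS_i^{n+1}$ is a constant multiple of
$\bM_i^{w+2}(M_i^{w+1})^{m-1}$. Hence Lemma~\ref{lem:limit}.c gives
\begin{equation}
\label{eq:tiny}
(\bS_i+\bD_i)^{n+1}\leq 5^{n+1}\,\bS_i^{n+1}=o(N_i^{2m+2}).
\end{equation}

Let $U_r\subseteq C(\CC)^m$ be the set of tuples all of whose entries
are within distance $r$ of the first. Let $0\leq f\leq 1$ be a smooth
function which equals $1$ on $U_r$ and is supported in $U_{2r}$. For
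each embedding of $K(W_i)$ over $v$, the probability measure
$c_1(\bS_i)^n/S_i^n$ pushes forward to a product measure $\nu^m$ on
$C(\CC)^m$. Divide $C(\CC)$ into $O(r^{-2})$ Borel sets $Z$ of diameter
at most $r$. By convexity,
$$\nu^m(U_r)\geq\sum_Z\nu(Z)^m\geq c'\,r^{2m-2},$$
where $c'>0$ is independent of $\nu$ and of small $r$. On the other
hand, $U_{2r}$ has volume $O(r^{2m-2})$. Averaging over the embeddings
and using Lemma~\ref{lem:geom}.b, we obtain
$$\frac{\bS_i^{n}\cdot\bI(f)}{S_i^n}\geq c'\,r^{2m-2},
\qquad
\frac{\bD_i^{n}\cdot\bI(f)}{\Delta_i^n}
\leq c''\,r^{2m-2}\sup_{U_{2r}}\chi,$$
with $c''$ independent of $i$ and $r$. The supremum tends to zero with
$r$. We may therefore fix $r$, $\lambda$, and $\delta>0$ such that for
all $i$, the first ratio is at least $\lambda+2\delta$ and the second is
at most $\lambda-2\delta$.

By Lemma~\ref{lem:perturb}.b, there is a fixed $t>0$ for which both
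$$\bS_i+tN_i^2\big(\bI(f)-\bI(\lambda+\delta)\big)
\quad\text{and}\quad
\bD_i+tN_i^2\big(\bI(\lambda-\delta)-\bI(f)\big)$$
are effective. Their sum is $\bS_i+\bD_i-\bI(2t\delta N_i^2)$.
Intersecting it with the $n$-th power of the nef bundle $\bS_i+\bD_i$
gives
$$(\bS_i+\bD_i)^{n+1}\geq 2t\delta N_i^2\,(S_i+\Delta_i)^n
\geq 2t\delta N_i^{2m+2},$$
which contradicts \eqref{eq:tiny}.
\qed

{\bf Proof of Theorem~\ref{thm:main}.}
The sequence $W_i=V-c_i$ is moderate, and $Q_i\in W_i$.
Lemma~\ref{lem:codim} proves (a), and it also shows that this sequence
is minimal. Translation by $c_i$ identifies $\bM_i$ with the bundle
$(\gamma_i-x)^*\bH$ on $C\times V$. By Lemmas~\ref{lem:formula}
and~\ref{lem:geom}.a, we have $\deg\gamma_i^*E>0$ and
$$\ell_i(\bB)=\frac{\bB\cdot\gamma_i^*\bE}{\deg\gamma_i^*E}+O(N_i^{-2}).$$
Part (b) now follows from Lemma~\ref{lem:limit}. For (c), take
$\bB=\bI(f)$ and use \eqref{eq:curv}.
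\qed

{\bf Proof of the Main Theorem.}
In each degree, only finitely many line bundles over $K$ satisfy the
given bound on $\hh(\xi(L))$, and each has finitely many Weierstrass
points. Hence $N_i=d_i-g+1$ tends to infinity. All three assertions are
statements about heights $h_{\bB}(P_i)$, with $\bB=\bI(f)$ in the case
of (b). We may therefore enlarge $K$ and fix a point $o\in C(K)$.

Take $A=J$ and $j(P)=P-o$, and let $\Theta$ be the sum of $g-1$ copies
of $j(C)$. The point $c_i=d_io-L_i$ lies in $J(K)$ and has height
$O(N_i^2)$. A point $P$ is a Weierstrass point of $L_i$ exactly when the
class $L_i-N_iP$, of degree $g-1$, is effective. That is, the condition
is
$$\gamma_i(P)=N_ij(P)+c_i\in-\Theta .$$
Theorem~\ref{thm:main} applies with $V=-\Theta$ and proves (a). It also
proves (b), because $c_1(j^*\bE)_v=g\mu_v$; see \cite{Zh1} and
\cite{Yua2}, Appendix~A.

For (c), write $2\bE=\bE_++\bE_-$, where $\bE_{\pm}=\bE\pm[-1]^*\bE$.
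The group $\Gamma=\ZZ j+J(K)$ is finitely generated. The maps
$\gamma\mapsto\gamma^*\bE_{\pm}$ extend to a quadratic and a linear map
from $\Gamma\otimes\QQ$ to a finite-dimensional space $\Lambda$ of
integrable bundles on $C$. Put
$$\bT_i=(j+c_i/d_i)^*\bE_+ .$$
These bundles have degree $2g$, they form a bounded sequence in
$\Lambda$, and $h_{\bT_i}(P)=\hh(P-L_i/d_i)$. Moreover,
$2N_i^{-2}\gamma_i^*\bE-\bT_i$ tends to zero in $\Lambda$. By
Theorem~\ref{thm:main}.b,
\begin{equation}
\label{eq:Tlimit}
h_{\bB}(P_i)=\frac{\bB\cdot\bT_i}{2g}+o(1)
\end{equation}
for every integrable $\bB$. Applying this to a basis of $\Lambda$, we
see that it remains true with $\bB=\bT_i$. Finally, Zhang's formula for
the height of a curve in its Jacobian (\cite{Zh2}, Section~3; see also
\cite{dJ2}) reads, in our normalization,
$$\bT_i^{2}=\frac{g}{g-1}\,\omega_a^2+4(g-1)\,\hh(\xi(L_i)).$$
Dividing by $2g$ gives (c).
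\qed

For an ample line bundle $L$ on $C$, let $\mathcal{W}(L)$ be the set of
all Weierstrass points of those powers of $L$ which have degree at least
$2g-1$. This set is infinite, since the weights are at most $g(g+1)/2$.

\begin{cor}
\label{cor:finite}
Let $C$ have genus $g\geq 2$, and let $L$ and $L'$ be ample line bundles
on $C$.
\begin{list}{\rm \alph{bean}.}{\usecounter{bean}}
\item $\mathcal{W}(L)$ has only finitely many points of any given degree
over $K$.
\item Let $v$ be a place of $K$, and let $F\neq\CC$ be a finite
extension of $K_v$. Then only finitely many points of $\mathcal{W}(L)$
have all their conjugates in $C(F)$.
\item $\mathcal{W}(L)\cap\mathcal{W}(L')$ is infinite if and only if $L$
and $L'$ have isomorphic positive powers.
\item Only finitely many points of $\mathcal{W}(L)$ occur with weight
greater than one.
\end{list}
\end{cor}

{\bf Proof.}
Part (a) follows from Northcott's theorem. For (b), the image of $C(F)$
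in $C_v^{\an}$ is compact and has $\mu_v$-measure zero, because $\mu_v$
is either a smooth form or a measure on a skeleton.

In (c), one implication is clear. For the other, note that the bundle
$\bT_i$ is the same for all powers of $L$. Call it $\bT$, and define
$\bT'$ from $L'$ in the same way. If there are infinitely many common
points, then \eqref{eq:Tlimit} with $\bB=\bT-\bT'$ gives
$(\bT-\bT')^2=0$. The bundle $\bT-\bT'$ has zero curvature at every
place, and its class is $2(\xi(L)-\xi(L'))$. By the Faltings--Hriljac
formula (see \cite{Zh1}), its square is $-4\hh(\xi(L)-\xi(L'))$. Thus
$\xi(L)=\xi(L')$, which means that $L$ and $L'$ have isomorphic powers.

For (d), let $L_i$ be a power of $L$, and let $b_0<\cdots<b_{N-1}$ be
the orders of vanishing of its sections at $P$. The weight is
$\sum(b_l-l)$. If it is at least two, then $b_{N-1}\geq N+1$ or
$b_{N-2}\geq N-1$. By the Riemann--Roch theorem, one of the classes
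$$L_i-(N+1)P,\qquad \omega-L_i+(N-1)P$$
is then effective. Both have degree $g-2$. Hence $(N\pm 1)j(P)+c_i$ lies
on one of two fixed subvarieties of codimension two, and
Theorem~\ref{thm:main}.a applies.
\qed

The second corollary is the abelian analogue of \cite{AMZ},
Corollary~1.3.

\begin{cor}
\label{cor:amz}
Let $C_0$ be a curve and $V$ a subvariety in an abelian variety over
$\bar{\QQ}$. Then the points $P\in C_0(\bar{\QQ})$ for which there is an
integer $n$ with $nP\in V$ and $[n]C_0\not\subseteq V$ have bounded
height.
\end{cor}

{\bf Proof.}
Suppose that $P_i$ are distinct such points, with heights tending to
infinity, and with corresponding integers $n_i$. Each $n$ accounts for
finitely many points. After passing to a subsequence and possibly
replacing $V$ by $-V$, we may assume that $N_i=n_i$ is positive and
tends to infinity. Write $C_0=z+j(C)$, where $C$ is the normalization
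and $j$ generates an abelian subvariety $A$, and lift the $P_i$ to $C$.
Then $N_ij(P_i)$ lies in $(V-N_iz)\cap A$, which is a proper subset of
$A$. By B\'ezout's theorem, its components through these points form a
moderate sequence, once we pass to a subsequence of constant dimension.
That sequence contains a minimal one, and Lemma~\ref{lem:limit}.a gives
a contradiction.
\qed

\section{Examples}
\label{sect:ex}

The Main Theorem has three hypotheses that are absent from the theorem
of Mumford and Neeman. The points must be distinct, the heights
$\hh(\xi(L_i))$ must be bounded, and the line bundles must be defined
over a fixed field. We show that none of the three can be omitted.

\begin{example}
\label{ex:hyper}
Let $C$ be hyperelliptic, and let $P$ be a fixed point of the
hyperelliptic involution, so that $\omega=\calO((2g-2)P)$. For every
$n\geq 2$, the bundle $\omega^{\otimes n}$ has a section vanishing to
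order $N+g-1$ at $P$. Thus $P$ is a Weierstrass point of all these
bundles, of weight greater than one. The class $P-\omega/(2g-2)$ has
height zero, whereas $\omega_a^2>0$ by \cite{Ull}. It would therefore
not be enough to assume that $d_i\to\infty$. The same example shows that
the finite set in Corollary~\ref{cor:finite}.d need not be empty.
\end{example}

\begin{example}
\label{ex:large}
Suppose that $C(K)$ is nonempty and $J(K)$ is infinite, and fix
$d\geq 2g-1$. The Weierstrass divisor of a line bundle $L$ of degree $d$
over $K$ is effective, of degree $gN^2$, and defined over $K$. Its class
is $NL+\binom{N}{2}\omega$. As $L$ varies, we obtain infinitely many
such divisors, and hence infinitely many Weierstrass points of degree at
most $gN^2$. By Northcott's theorem, their heights are unbounded. Since
this happens for each $d$, the bound on $\hh(\xi(L_i))$ is needed even
when $d_i\to\infty$.
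\end{example}

\begin{example}
\label{ex:field}
Let $x\in K(C)$ be nonconstant, and choose distinct points $P_i$ at
which $x$ is a root of unity. For any $d_i\geq 2g-1$, the point $P_i$ is
a Weierstrass point of $L_i=\calO(d_iP_i)$. The $P_i$ have bounded
height, and so $\hh(\xi(L_i))$ is bounded, but $L_i$ is in general
defined only over $K(P_i)$. At an archimedean place, all conjugates of
$P_i$ lie on the closed set $|x|_v=1$, which has $\mu_v$-measure zero.
The orbits therefore do not equidistribute to $\mu_v$.
\end{example}

Two questions remain beyond our method. The first is the question of
\cite{AMZ} for abelian schemes over $C$ which are not isotrivial. There
the ambient variety is no longer a product, and the weighted index used
in Lemma~\ref{lem:key} has no evident meaning. The second concerns the
size of the Galois orbits. A torsion point of order $N$ on an elliptic
curve has degree at least a constant times a positive power of $N$. By
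Corollary~\ref{cor:finite}.a, the degree of a point of $\mathcal{W}(L)$
tends to infinity with the least exponent $n$ for which it is a
Weierstrass point of $L^{\otimes n}$. We do not know whether it grows
like a power of $n$.

\end{document}
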